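\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={15cm,23cm}]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\sL}{\mathsf L}
\newcommand{\ee}{\mathrm e}
\newcommand{\Ord}{\mathrm O}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Scarring and quantum periods for eigenfunctions of cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
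We prove that all eigenfunctions of a quantised cat map equidistribute as soon
as the period $P$ of the map modulo the inverse Planck constant $N$ satisfies
$\log P/\sqrt{\log N}\to\infty$. For prime $N$ it is enough that
$P\geq\exp((\log N)^\delta)$ for some $\delta>0$. Earlier criteria required $P$
to be at least a power of $N$. Our result holds in every even dimension, for
hyperbolic maps whose powers are irreducible.

We also show that a stretched-exponential condition cannot be avoided. On the
two-torus there are maximally scarred eigenfunctions, with half their mass at a
fixed point, for periods exceeding $\exp((\log N)^{1/3})$.
\end{abstract}

\section{Introduction}

Can the eigenfunctions of a chaotic system keep a fixed share of their mass on
an unstable periodic orbit in the semiclassical limit? The question grew out of
Heller's observation of scars \cite{Hel}. On negatively curved manifolds the
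quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts
that they cannot. A recent account of the subject is \cite{Non}.

The best known counterexample in a chaotic model comes from the cat maps, the
hyperbolic automorphisms of the torus quantised by Hannay and Berry \cite{HB}.
Almost all of their eigenfunctions equidistribute \cite{BDB}, as do all
eigenfunctions of Hecke type \cite{KR1}. Nevertheless Faure, Nonnenmacher and
De Bi\`evre \cite{FNDB} found eigenfunctions with half of their mass on a
periodic orbit, and no larger share is possible \cite{FN}. Their construction
needs eigenspaces of enormous dimension. Berkolaiko and Winn \cite{BW} obtained
half-localised states on star graphs, and stressed that the eigenvalues there
are simple. How much degeneracy a scar requires in a hyperbolic system has
remained unclear, as was pointed out in \cite{AKN}. This article takes up that
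question for cat maps.

The degeneracy of a cat map is governed by one integer, the order $P(N)$ of its
matrix modulo the inverse Planck constant $N$. The propagator has
$\Ord(P(N))$ distinct eigenvalues. The scars of \cite{FNDB} occur at the
shortest possible periods, of size $\log N$, which had been singled out in
\cite{BonDB}. At the other extreme, Kurlberg and Rudnick \cite{KR2} proved that
all eigenfunctions equidistribute when $P(N)$ is somewhat larger than $N^{1/2}$,
which is the case for almost all $N$. Bourgain \cite{Bou} showed that
$P(N)\geq N^\delta$ suffices for prime $N$. Kurlberg, Ostafe, Rudnick and
Shparlinski \cite{KORS} extended the result for almost all $N$ to higher
dimensions. These proofs count solutions of congruences or estimate exponential
sums, and they need periods of polynomial size. We know of no earlier result,
in either direction, that decides the question for periods such as
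$(\log N)^{10}$ or $\exp((\log N)^{3/4})$ on the two-torus.

We show that the transition takes place on a stretched-exponential scale.
Eigenfunctions equidistribute for every sequence of $N$ along which $\log P(N)$
is much larger than $(\log N)^{1/2}$, with no further arithmetic condition. On
the other hand, maximal scars exist with $\log P(N)$ larger than
$(\log N)^{1/3}$. So a logarithmic period is not necessary for scarring, but a
degeneracy far greater than was previously known is necessary.

No exponential sum is estimated in our argument. We show that a scar forces a
power of the classical matrix to satisfy, modulo $N$, an equation of small
degree all of whose roots are roots of unity. Conversely, equations of this kind
produce scars. Two steps adapt known ideas. We find almost periods by random
sampling of a Fourier series, as Croot, {\L}aba and Sisask do in \cite{CLS}. We
recognise roots of unity through Dobrowolski's theorem \cite{Dob}, which
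Konyagin \cite{Kon} used in a similar way for geometric progressions modulo a
prime.

\section{Quantum cat maps}

We recall only what is needed, and refer to \cite{HB,KR1,Kel} for details. Write
$\ee(x)=\exp(2\pi\mathrm ix)$. For $v=(v_1,v_2)$ and $w=(w_1,w_2)$ in
$\Z^n\times\Z^n$ let $\omega(v,w)=v_1\cdot w_2-v_2\cdot w_1$. The Weyl operators
on $L^2((\Z/N\Z)^n)$ are
\begin{equation}\label{eq:weyl}
 T(v)\psi(x)=\ee\Big(\frac{v_1\cdot v_2}{2N}+\frac{v_2\cdot x}{N}\Big)\psi(x+v_1).
\end{equation}
They are unitary, act irreducibly, depend only on $v$ modulo $2N$, and satisfy
\begin{equation}\label{eq:ccr}
 T(v)T(w)=\ee\Big(\frac{\omega(v,w)}{2N}\Big)T(v+w).
\end{equation}
A smooth function $f$ on $\T^{2n}$ is quantised as
$\Op_N(f)=\sum_v\hat f(v)T(v)$. If $f\geq0$ then $\Op_N(f)\geq-o(1)$ as
$N\to\infty$.

A matrix $A\in\mathrm{Sp}(2n,\Z)$ defines the map $x\mapsto A^{\mathsf T}x$ of
the torus. Its quantisation is a unitary operator $U=U_N$, unique up to a phase,
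with
\begin{equation}\label{eq:egorov}
 U^{-1}T(v)U=T(Av)\qquad\text{for all }v.
\end{equation}
It exists whenever $N$ is even, and for all $N$ if, for example,
$A\equiv I\pmod 2$. We only consider $N$ for which it exists. Let $P(N)$ be the
order of $A$ modulo $N$. By irreducibility $U^{P(2N)}$ is a scalar, and
$P(2N)/P(N)$ is bounded.

A \emph{quantum limit} is a probability measure $\mu$ such that
$\langle\psi,\Op_N(f)\psi\rangle\to\int f\,\mathrm d\mu$ for all smooth $f$,
along some sequence of normalised eigenvectors $\psi$ of $U_N$ with
$N\to\infty$. \emph{Quantum unique ergodicity} holds along a sequence of $N$ if
the only quantum limit arising from it is Lebesgue measure. Equivalently,
$\langle\psi,T(k)\psi\rangle\to0$ for each $k\neq0$, uniformly over the
eigenvectors. The following result of Faure and Nonnenmacher limits the strength
of scars.

\begin{theorem}[\cite{FN}]\label{thm:fn}
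Let $n=1$ and let $A$ be hyperbolic. In every quantum limit the weight of the
Lebesgue component is at least the weight of the pure point component.
\end{theorem}

We call $A$ \emph{admissible} if it has no eigenvalue of modulus one and the
characteristic polynomial of $A^a$ is irreducible over $\Q$ for every $a\geq1$.
When $n=1$ this just says that $|\tr A|>2$. When $n>1$ some such hypothesis is
needed, since rational invariant isotropic subspaces give rise to scars
\cite{Kel}. Our first result bounds the period in the presence of any departure
from equidistribution.

\begin{theorem}\label{thm:main}
Let $A$ be admissible, let $k\in\Z^{2n}\setminus\{0\}$ and let
$\alpha,\delta\in(0,1)$. There are constants $C$ and $N_0$ with the following
property. If $N\geq N_0$ and $U_N$ has a normalised eigenvector with
$|\langle\psi,T(k)\psi\rangle|\geq\alpha$, then
\begin{equation}\label{eq:main1}
 P(N)\leq\exp\big(C\sqrt{\log N}\big),
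\end{equation}
and
\begin{equation}\label{eq:main2}
 P(p)\leq\exp\big((\log N)^\delta\big)\qquad\text{for every prime }p\mid N.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:que}
Let $A$ be admissible. Quantum unique ergodicity holds along any sequence
$N\to\infty$ for which
\begin{itemize}
\item[(a)] $\log P(N)/\sqrt{\log N}\to\infty$, or
\item[(b)] for some fixed $\delta>0$, each $N$ has a prime factor $p$ with
$P(p)>\exp((\log N)^\delta)$.
\end{itemize}
\end{corollary}

The primes with $P(p)\leq Y$ divide $\prod_{t\leq Y}\det(A^t-I)$, so there are
$\Ord(Y^2)$ of them. Hence, for any $\delta>0$, quantum unique ergodicity holds
along all primes outside a set with $\Ord(\exp((\log X)^\delta))$ elements up to
$X$.

Our second result shows that \eqref{eq:main1} has the right form.

\begin{theorem}\label{thm:scar}
Let $A\in\mathrm{SL}(2,\Z)$ with $\tr A>2$. There is a sequence of even integers
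$N\to\infty$ with
\begin{equation}\label{eq:long}
 \frac{\log P(N)}{(\log N)^{1/3}}\to\infty,
\end{equation}
and a sequence of eigenvectors of $U_N$, whose quantum limit is
$\frac12\delta_0+\frac12\mathrm{Leb}$.
\end{theorem}

To compare with the literature, let $\gamma_*$ be the infimum of those $\gamma$
for which $P(N)\geq\exp((\log N)^\gamma)$ implies quantum unique ergodicity on
the two-torus. The results of \cite{FNDB,KR2,Bou} leave open every value from
$0$ to $1$. Theorems \ref{thm:main} and \ref{thm:scar} give
\begin{equation}\label{eq:gamma}
 \tfrac13\leq\gamma_*\leq\tfrac12 .
\end{equation}
We have not determined $\gamma_*$ exactly. Nor does our method give the power
saving in the rate of convergence that \cite{Bou} obtains for much longer
periods.

Theorem \ref{thm:main} is proved in section \ref{sec:que} and theorem
\ref{thm:scar} in section \ref{sec:scar}. Two lemmas of a purely arithmetic
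nature are proved in the appendices.

\section{Cat maps with long periods}\label{sec:que}

In this section $A$, $k$, $\alpha$ and $\delta$ are fixed as in theorem
\ref{thm:main}, and positive constants $C,c,\ldots$ depend only on them. We
assume that $N$ is large and that $\psi$ is a normalised eigenvector with
$|\langle\psi,T(k)\psi\rangle|\geq\alpha$. We put
\[
 \Lambda=\log N,\qquad \beta=\alpha^2,\qquad
 \theta_t=\frac{\omega(k,A^tk)}{N}\quad(t\in\Z).
\]

\subsection{Sketch of the main ideas}

The operators $T(k)^*$ and $T(A^tk)$ commute up to the phase $\ee(\theta_t)$.
Multiplying them in the two possible orders gives two correlation functions of
$\psi$, whose ratio is $\ee(\theta_t)$. Both are positive definite, and neither
is small on average. Positive definite functions are almost periodic at most
points. So $\theta_t$ is nearly constant modulo one along many long
progressions $t+jb$.

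The error is a small real sequence in $j$. Using hyperbolicity we show that its
Hankel matrices are small in trace norm. Their determinants are rational numbers
whose denominators divide a fixed power of $N$, whatever the size of the matrix.
They must therefore vanish once the size is about $\Lambda/\log\Lambda$. This
gives an exact linear recurrence with a bounded solution, and such a recurrence
can be taken to be cyclotomic.

A product of cyclotomic polynomials of degree $d$ has roots of common order at
most $\exp(C\sqrt{d\log d})$, which is the source of \eqref{eq:main1}. Repeated
prime factors of $N$ need a separate, simpler argument.

\subsection{Some spectral and algebraic facts}

We write $\E_t$ for the mean value of a periodic function of $t\in\Z$.

\begin{lemma}\label{lem:pd}
There are probability measures $\sigma,\sigma'$ on finite subsets of $\Q/\Z$
such that $g(t)=\int\ee(t\xi)\,\mathrm d\sigma(\xi)$ and
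$h(t)=\int\ee(t\xi)\,\mathrm d\sigma'(\xi)$ satisfy
\begin{equation}\label{eq:ratio}
 h(t)=\ee(\theta_t)g(t)\quad\text{for all }t,\qquad\text{and}\qquad
 \E_t\,h(t)\geq\beta .
\end{equation}
\end{lemma}

\begin{proof}
Choose the phase of $U$ so that $U\psi=\psi$. Then $U^{P(2N)}=I$. With
$T=T(k)$, define
\begin{align*}
 g(t)&=\langle\psi,T^*T(A^tk)\psi\rangle=\langle T\psi,U^{-t}T\psi\rangle,\\
 h(t)&=\langle\psi,T(A^tk)T^*\psi\rangle=\langle T^*\psi,U^{t}T^*\psi\rangle .
\end{align*}
The spectral theorem supplies $\sigma$ and $\sigma'$, and \eqref{eq:ccr} gives
$h=\ee(\theta)g$. The mean of $h$ is the squared norm of the projection of
$T^*\psi$ onto the fixed space of $U$. That space contains $\psi$, so the mean is
at least $\alpha^2$.
\end{proof}

Nothing else about $\psi$ will be used. Let $\cO=\Z[A]$. This ring has the
$\Z$-basis $I,A,\ldots,A^{2n-1}$, it contains $A^{-1}$, and $\cO\otimes\Q$ is a
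field. Let $\tilde P(m)$ be the order of $A$ in $\cO/m\cO$, so that
$P(m)\leq\tilde P(m)\leq m^{2n}$. For $X\in\cO$ put $\sL(X)=\omega(k,Xk)$. Thus
$\theta_t=\sL(A^t)/N$.

\begin{lemma}\label{lem:alg}
There are $C_0,\rho>1$ such that the following hold for every $a\geq1$.
\begin{itemize}
\item[(i)] There is an integer $1\leq E_a\leq C_0^a$ such that, for all
$X\in\cO$ and $m\geq1$, the congruences $\sL(A^{ia}X)\equiv0\pmod m$,
$0\leq i<2n$, imply $E_aX\in m\cO$.
\item[(ii)] The coefficients of $\det(zI-A^a)=\sum_{i=0}^{2n}c_iz^i$ satisfy
$\sum_i|c_i|\leq C_0^a$. If $a\geq C_0$, then also
$\sum_{i\neq n}|c_i|\leq C_0\rho^{-a}|c_n|$.
\end{itemize}
\end{lemma}

\begin{proof}
By irreducibility the vectors $A^tk$ span $\Q^{2n}$, so $\sL\neq0$. Hence
$\sL(XY)$ is a non-degenerate bilinear form on the field $\cO\otimes\Q$. By
admissibility the matrices $A^{ia}$, $0\leq i<2n$, form a basis of this field.
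So the integer matrix $(\sL(A^{ia+j}))_{0\leq i,j<2n}$ is non-singular. Let $E_a$
be the modulus of its determinant. Then (i) follows from Cramer's rule.

Exactly $n$ eigenvalues of $A$ lie outside the unit circle, and the others are
their inverses. Let $\rho$ be the least modulus of the former. Their product
exceeds in modulus, by a factor at least $\rho$, the product of any other subset
of the eigenvalues. Writing the $c_i$ as elementary symmetric functions gives
(ii).
\end{proof}

We use Szemer\'edi's theorem \cite{Sze} in the following form. Given $\beta'>0$
and $r$, there is a $K$ such that, for every $\ell\geq1$, every periodic subset
of $\Z$ of density at least $\beta'$ contains an $r$-term progression with
common difference in $\{\ell,2\ell,\ldots,K\ell\}$. Indeed, by averaging, the set
contains at least $\beta'K$ of the points $t+i\ell$, $0\leq i<K$, for some $t$,
and the usual finite statement applies.

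We can now state the two propositions on which theorem \ref{thm:main} rests.

\begin{proposition}\label{prop:cyc}
There are positive integers $b\leq\exp(\Lambda^{\delta/2})$ and $E\leq\Lambda$,
and a product $F$ of cyclotomic polynomials, not necessarily distinct, such that
\[
 \deg F\leq\frac{C\Lambda}{\log\Lambda}\qquad\text{and}\qquad E\,F(A^b)\in N\cO .
\]
\end{proposition}

\begin{proposition}\label{prop:rep}
Suppose that $m\geq1$ and that $A^m-I$ lies in $4\cO$ and in $p\cO$ for every
prime $p\mid N$. Then $\tilde P(N)\leq Cm$.
\end{proposition}

We first deduce the theorem, and then prove the propositions.

\begin{proof}[Proof of theorem \ref{thm:main}]
Take $b,E,F$ from proposition \ref{prop:cyc}. Let $Q$ be the least common
multiple of those $m$ for which the cyclotomic polynomial $\Phi_m$ divides $F$.
Each such $m$ satisfies $m\leq2\varphi(m)^2\leq\Lambda^2$. By lemma
\ref{lem:lcm} in appendix \ref{app:lcm}, $\log Q\leq C\sqrt\Lambda$.

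Let $\Delta$ be the modulus of the discriminant of the characteristic polynomial
of $A$, and let $p\mid N$ be prime. If $p\nmid E\Delta$, then $\cO/p\cO$ is a
product of at most $2n$ fields. In each of them $A^b$ is a root of some
$\Phi_m$ dividing $F$, so that $A^{bm}=1$ there. Therefore $\tilde P(p)$ divides
$bQ$, and $\tilde P(p)\leq b\Lambda^{4n}$. If $p\mid E\Delta$, then
$\tilde P(p)\leq(\Lambda\Delta)^{2n}$. This proves \eqref{eq:main2}.

It also shows that $m=bQ\tilde P(4E\Delta)$ satisfies the hypothesis of
proposition \ref{prop:rep}. Hence $P(N)\leq CbQ\Lambda^{2n}$, and
\eqref{eq:main1} follows because $\delta/2<1/2$.
\end{proof}

\subsection{A cyclotomic relation}

\begin{proof}[Proof of proposition \ref{prop:cyc}]
Set
\[
 \varepsilon=\Lambda^{-\delta/6},\qquad J=\lfloor\Lambda^5\rfloor,\qquad
 M=\lceil\varepsilon^{-2}(\log\Lambda)^2\rceil,\qquad \eta=18\varepsilon/\beta .
\]

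\emph{Step 1: an almost period.} Draw $\xi_1,\ldots,\xi_M$ independently from
$\sigma$, and put $\tilde g(t)=M^{-1}\sum_i\ee(t\xi_i)$. Define $\tilde h$ in the
same way from $\sigma'$. For each $t$, Hoeffding's inequality bounds the
probability that $|\tilde g(t)-g(t)|>\varepsilon$ by
$4\exp(-M\varepsilon^2/4)$, and likewise for $h$. We may therefore fix the $2M$
frequencies so that the periodic set
\[
 \mathcal X=\{t:|\tilde g(t)-g(t)|>\varepsilon\text{ or }
 |\tilde h(t)-h(t)|>\varepsilon\}
\]
has density at most $8\exp(-\frac14(\log\Lambda)^2)=o(1/J)$.

By Dirichlet's theorem there is an integer
\[
 1\leq b\leq\lceil2J/\varepsilon\rceil^{2M}\leq\exp(\Lambda^{\delta/2})
\]
with $\dist(b\xi,\Z)\leq\varepsilon/2J$ for each of the $2M$ frequencies $\xi$.
For $0\leq j\leq2J$, a shift by $jb$ then changes $\tilde g$ and $\tilde h$ by at
most $2\pi\varepsilon$.

Let $\mathcal G$ be the set of $t$ such that $|g(t)|\geq\beta/2$ and
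$t+jb\notin\mathcal X$ for all $0\leq j\leq2J$. We have $|g|=|h|\leq1$ and
$\E_t|g|\geq\beta$. So the first condition holds on a set of density at least
$\beta/2$, and $\mathcal G$ has density at least $\beta/3$. For $t\in\mathcal G$
and $0\leq j\leq2J$ the numbers
\begin{equation}\label{eq:yz}
 y_j=\frac{g(t+jb)}{g(t)}-1,\qquad z_j=\frac{h(t+jb)}{h(t)}-1
\end{equation}
have modulus at most $(2+2\pi)\varepsilon\cdot2/\beta\leq\eta$. Define
\begin{equation}\label{eq:x}
 x^t_j=\frac{1}{2\pi\mathrm i}\big(\log(1+z_j)-\log(1+y_j)\big),
\end{equation}
with principal logarithms. By \eqref{eq:ratio}, $x_j^t$ is real and
\begin{equation}\label{eq:lift}
 x_j^t\equiv\theta_{t+jb}-\theta_t\pmod1,\qquad |x_j^t|\leq\eta .
\end{equation}

\emph{Step 2: trace norms.} Fix $m\leq\Lambda$ and
$s_1,\ldots,s_m\in\{0,\ldots,J\}$. For a sequence $x=(x_j)$ let $H(x)$ be the
$m\times m$ matrix with entries $x_{s_p+q}$, where $1\leq p\leq m$ and
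$0\leq q<m$. We claim that its trace norm satisfies
\begin{equation}\label{eq:tr1}
 \|H(x^t)\|_1\leq Cm\qquad\text{for all }t\in\mathcal G .
\end{equation}
The sequence $\ee(j\xi)$ gives a matrix of rank one and trace norm $m$. The
sequences in \eqref{eq:yz} are Fourier transforms of complex measures of total
variation at most $3/\beta$. So their $r$th powers give matrices of trace norm
at most $m(3/\beta)^r$.

Expand the logarithms in \eqref{eq:x} up to order $r_0=\lceil3/\delta\rceil$.
These terms contribute at most $Cm$. The remainder has entries bounded by
$\eta^{r_0}\leq C\Lambda^{-1/2}$. Its trace norm is at most $\sqrt m$ times its
Hilbert--Schmidt norm, hence at most $Cm^{3/2}\Lambda^{-1/2}\leq Cm$. This proves
\eqref{eq:tr1}.

\emph{Step 3: the gain from hyperbolicity.} Let $K$ be the constant in
Szemer\'edi's theorem for density $\beta/3$ and $4n$ terms, and put
\[
 \ell=\Big\lfloor\frac{\log(1/\varepsilon)}{2K\log C_0}\Big\rfloor .
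\]
There is a progression $t_i=t_0+ia$, $0\leq i<4n$, in $\mathcal G$ with
$\ell\leq a\leq K\ell$. Note that
\begin{equation}\label{eq:a}
 C_0^a\leq\varepsilon^{-1/2}\qquad\text{and}\qquad \rho^{-a}\leq\Lambda^{-c}.
\end{equation}
Let $c_i$ be as in lemma \ref{lem:alg}. By the Cayley--Hamilton theorem,
$\sum_ic_i\theta_{t+ia}=0$ for every $t$. So by \eqref{eq:lift}, for
$0\leq l<2n$ and $0\leq j\leq 2J$, the number
\[
 \sum_{i=0}^{2n}c_i\,x_j^{t_{l+i}}
\]
is an integer. Its modulus is at most $\varepsilon^{-1/2}\eta<1$, so it is zero.

Solve this identity for the middle term, and apply lemma \ref{lem:alg}(ii),
\eqref{eq:tr1} and \eqref{eq:a}. We obtain a constant $\kappa>0$ such that
\begin{equation}\label{eq:tr2}
 \|H(x^{t_i})\|_1\leq m\Lambda^{-\kappa}\qquad\text{for }n\leq i<3n .
\end{equation}

\emph{Step 4: the determinants vanish.} Fix $n\leq i<3n$ and take $m=d+1$, where
\[
 d=\Big\lfloor\frac{(2n+1)\Lambda}{\kappa\log\Lambda}\Big\rfloor .
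\]
Then $m\leq\Lambda$ for large $N$. Apply the inequality of arithmetic and
geometric means to the singular values. By \eqref{eq:tr2},
\begin{equation}\label{eq:det}
 |\det H(x^{t_i})|\leq\Lambda^{-\kappa m}<N^{-(2n+1)} .
\end{equation}
On the other hand, \eqref{eq:lift} shows that $H(x^{t_i})=Z+B/N$, where $Z$ is an
integer matrix and
\[
 B_{pq}=\sL\big(A^{t_i+s_pb}\cdot A^{qb}\big)-\sL(A^{t_i}).
\]
The integer matrix $B$ has rank at most $2n+1$, because $\cO$ has rank $2n$. So
$\det(Z+wB)$ is an integer polynomial in $w$ of degree at most $2n+1$, and
$N^{2n+1}\det H(x^{t_i})$ is an integer. By \eqref{eq:det} it is zero.

The rows $s_p$ were arbitrary. Hence the matrix with entries $x^{t_i}_{s+q}$,
$0\leq s\leq J$, $0\leq q\leq d$, has rank at most $d$.

\emph{Step 5: conclusion.} Let $S$ be the shift, $(Sx)_j=x_{j+1}$. The numbers
$Nx_j^{t_i}$ are integers of modulus at most $N$. Lemma \ref{lem:kron} in
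appendix \ref{app:kron} gives a product $F_i$ of cyclotomic polynomials, of
degree at most $d$, with $(F_i(S)x^{t_i})_j=0$ for $d\leq j\leq J$. Put
\[
 F(z)=(z-1)\prod_{i=n}^{3n-1}F_i(z),
\]
so that $\deg F\leq2nd+1\leq J-d$. Then $(F(S)x^{t_i})_d=0$ for $n\leq i<3n$.
Reduce this modulo one, using \eqref{eq:lift} and $F(1)=0$. We find
\[
 \sL\big(A^{ia}\cdot A^{t_n+db}F(A^b)\big)\equiv0\pmod N\qquad(0\leq i<2n).
\]
Since $A$ is a unit of $\cO$, lemma \ref{lem:alg}(i) gives $E_aF(A^b)\in N\cO$.
Finally $E_a\leq\varepsilon^{-1/2}\leq\Lambda$ by \eqref{eq:a}.
\end{proof}

\subsection{Repeated prime factors}

\begin{proof}[Proof of proposition \ref{prop:rep}]
For non-zero $X\in\cO$ let $v_p(X)$ be the largest $e$ with $X\in p^e\cO$. By the
hypothesis and the binomial theorem,
\begin{equation}\label{eq:lte}
 v_p(A^{mj}-I)=v_p(A^m-I)+v_p(j)\qquad(p\mid N,\ j\geq1).
\end{equation}
Write $N=\prod p^{e_p}$ and $f_p=\max\{0,e_p-v_p(A^m-I)\}$, so that
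$f_p\leq e_p-1$. Put
\[
 R_0=\prod p^{f_p},\qquad R=\prod p^{\lceil f_p/2\rceil},\qquad m'=mR_0/R .
\]
By \eqref{eq:lte}, $\tilde P(N)\leq mR_0\leq mR^2$. It is therefore enough to
bound $R$.

Also by \eqref{eq:lte}, $A^{m'}=I+(N/R)Y$, where $Y\in\cO$ and $Y\notin p\cO$ for
every prime $p\mid R$. Since $R^2\mid N$, we have
$A^{jm'}\equiv I+j(N/R)Y$ modulo $N\cO$. Thus
\[
 \theta_{t+jm'}\equiv\theta_t+\frac{jw_t}{R}\pmod1,\qquad
 \text{where }w_t=\sL(A^tY).
\]
Insert this in \eqref{eq:ratio} and average first over $j$:
\[
 \beta\leq\E_t\Big|\E_j\,\ee(jw_t/R)\,g(t+jm')\Big|
 \leq\E_t\,\sigma\big\{\xi:m'\xi\equiv-w_t/R\pmod 1\big\}.
\]
The sets on the right are disjoint for distinct residues $w_t$ modulo $R$, and
$\sigma$ has mass one. So some residue is taken by $w_t$ on a periodic set of
density at least $\beta$.

By Szemer\'edi's theorem, $w_t$ is constant modulo $R$ on a progression
$t,t+a,\ldots,t+2na$ with $1\leq a\leq C$. Taking differences gives
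\[
 \sL\big(A^{ia}\cdot A^t(A^a-I)Y\big)\equiv0\pmod R\qquad(0\leq i<2n),
\]
whence $E_a(A^a-I)Y\in R\cO$. The adjugate of $A^a-I$ belongs to $\cO$, so
$E_a\det(A^a-I)Y\in R\cO$. As no prime factor of $R$ divides $Y$, the integer $R$
divides $E_a\det(A^a-I)$. This number is non-zero and bounded.
\end{proof}

\section{Maximal scars with long periods}\label{sec:scar}

We now take $n=1$ and $\tr A>2$. Let $\lambda>1$ be the larger eigenvalue of
$A$, and let
\[
 u_t=\frac{\lambda^t-\lambda^{-t}}{\lambda-\lambda^{-1}}\in\Z,
 \qquad\text{so that}\qquad A^t=u_tA-u_{t-1}I .
\]
For positive $s$ and $t$ we have $u_t\leq\lambda^t$,
$u_{s+t}\geq\lambda^su_t$ and $\gcd(u_s,u_t)=u_{\gcd(s,t)}$. Constants in this
section depend only on $A$.

The modulus $u_L$ has a logarithmic period, of the kind used in
\cite{BonDB,FNDB}. We multiply it by many factors that lengthen the period, while
keeping the Weyl operators nearly commutative for half of the time.

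\subsection{The choice of modulus}

Let $x$ be a large integer, and let $q$ run over the odd primes up to $x$. The
sequence $u_t$ is periodic modulo $4$, so we can choose
$L=x\sqrt{\log x}+\Ord(1)$ with $4\mid u_L$. Define the even integer $N$ by
\begin{equation}\label{eq:N}
 2N=u_L\prod_q\frac{u_{qL}}{u_L}.
\end{equation}
Put $y=\lambda^L$ and $F(z)=(z-1)\prod_q\Phi_q(z)$. The degree $D$ of $F$ is odd,
and \eqref{eq:N} reads
\begin{equation}\label{eq:NF}
 2N(\lambda-\lambda^{-1})=y^{-D}F(y^2).
\end{equation}
Chebyshev's estimates give $D=\Ord(x^2/\log x)$, and so
\begin{equation}\label{eq:size}
 \log N=\Ord\big(x^3/\sqrt{\log x}\big).
\end{equation}

\begin{lemma}\label{lem:period}
For large $x$, every $q$ divides $P(N)$.
\end{lemma}

\begin{proof}
Let $P=P(N)$, and let $\gamma\neq0$ be an off-diagonal entry of $A$. Then
$N\mid\gamma u_P$. The integer $u_{qL}/u_L$ divides both $N$ and $u_{qL}$, so it
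divides $\gamma u_{\gcd(P,qL)}$. If $qL\nmid P$, this would give
$\lambda^{(q-1)L}\leq|\gamma|\lambda^{qL/2}$. That is false for large $L$, since
$q\geq3$.
\end{proof}

\begin{lemma}\label{lem:small}
Fix $\kappa>0$. For large $x$, if $\dist(t,2L\Z)\leq(1-\kappa)L$ then
$\dist(u_t/2N,\Z)\leq\exp(-x)$.
\end{lemma}

\begin{proof}
The roots $\zeta$ of $F$ are simple. We have $|F'(1)|\geq1$. If $\zeta$ has order
$q$, then
\[
 |F'(\zeta)|=q\prod_{q'\neq q}\frac{|\zeta^{q'}-1|}{|\zeta-1|}
 \geq\prod_{q'\neq q}\frac2x .
\]
Hence $W=\sum_\zeta|F'(\zeta)|^{-1}\leq\exp(Cx)$.

Since $u_{-t}=-u_t$, we may write $t=2jL+s$ with $j\geq0$ and
$|s|\leq(1-\kappa)L$. Let $j'=j+(D-1)/2$. By \eqref{eq:NF}, $u_t/2N$ is the trace
from $\Q(\lambda)$ to $\Q$ of
\[
 \frac{\lambda^ty^D}{F(y^2)}=\lambda^sy\,\frac{(y^2)^{j'}}{F(y^2)} .
\]
As $F$ is monic, there is a polynomial $G\in\Z[z]$ with
\[
 \frac{z^{j'}}{F(z)}=G(z)+\Sigma(z),\qquad
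 \Sigma(z)=\sum_\zeta\frac{\zeta^{j'}}{F'(\zeta)(z-\zeta)}\in\Q(z).
\]
The term containing $G$ contributes an integer to the trace. The other term
contributes $\lambda^sy\Sigma(y^2)+\lambda^{-s}y^{-1}\Sigma(y^{-2})$. Now
$|\Sigma(y^2)|\leq2W/y^2$ and $|\Sigma(y^{-2})|\leq2W$. So this contribution has
modulus at most $4W\lambda^{-\kappa L}$. The lemma follows because
$L/x\to\infty$.
\end{proof}

\subsection{Construction of the scars}

Let $\Omega$ be a common multiple of $2L$ and $P(2N)$. For fixed
$0<\kappa<\frac12$ put
\[
 \mathcal I=\{0\leq t<\Omega:\dist(t,2L\Z)\leq(\tfrac12-\kappa)L\}.
\]
Then $|\mathcal I|/\Omega\to\frac12-\kappa$ as $x\to\infty$. We first find a
state that sits at the fixed point at most of these times.

\begin{proposition}\label{prop:state}
There are unit vectors $\phi$ such that, for each fixed $k\in\Z^2$,
\[
 \frac1{|\mathcal I|}\sum_{t\in\mathcal I}\langle\phi,T(A^tk)\phi\rangle\to1
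 \qquad\text{as }x\to\infty .
\]
\end{proposition}

\begin{proof}
Let $e_1,e_2$ be the standard basis of $\Z^2$, and define a random vector $X$ as
follows. With probability $\frac12$ it is zero. Otherwise it is $A^tv$, with $t$
uniform in $\mathcal I$ and $v$ uniform in $\{\pm e_1,\pm e_2\}$. The operator
$B=\E\,T(X)$ is self-adjoint, and $0\leq B\leq1$. We have
\[
 \omega(A^sv,A^tw)=u_{t-s}\,\omega(v,Aw)-u_{t-s-1}\,\omega(v,w).
\]
For $s,t\in\mathcal I$ and large $x$, lemma \ref{lem:small} applies to both
$t-s$ and $t-s-1$. So any two values $X,X'$ of our random vector satisfy
\begin{equation}\label{eq:comm}
 \dist\big(\omega(X,X')/2N,\Z\big)\leq C\exp(-x).
\end{equation}

Let $\Pi$ be the parity operator, $\Pi\psi(j)=\psi(-j)$. Since $N$ is even,
\eqref{eq:weyl} shows that $\tr(\Pi T(v))$ equals $2$ if $v\in2\Z^2$, and is zero
otherwise. Take $m=2x^4$, and let $X_1,\ldots,X_m$ be independent copies of $X$.
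By \eqref{eq:ccr},
\[
 \tr(\Pi B^m)=2\,\E\Big[\ee\Big(\sum_{i<j}\frac{\omega(X_i,X_j)}{2N}\Big)\,
 \mathbf 1\{X_1+\cdots+X_m\in2\Z^2\}\Big].
\]
By \eqref{eq:comm}, the phase factor has real part at least $\frac12$ when $x$ is
large. The event in the indicator says that two independent, identically
distributed half-sums agree in $(\Z/2\Z)^2$. It therefore has probability at
least $\frac14$. Hence $N\|B\|^m\geq\frac14$, and $\|B\|\to1$ by
\eqref{eq:size}.

Let $\phi$ be a normalised eigenvector for the largest eigenvalue of $B$. Then
the average over $t\in\mathcal I$ of $\|T(A^te_i)\phi-\phi\|^2$ tends to zero for
$i=1,2$. Finally, by \eqref{eq:ccr},
\[
 T(A^tk)=\ee\Big(-\frac{k_1k_2}{2N}\Big)T(A^te_1)^{k_1}T(A^te_2)^{k_2},
\]
and the proposition follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:scar}]
By lemma \ref{lem:period} and Chebyshev's estimates, $\log P(N)\geq cx$. Together
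with \eqref{eq:size} this gives \eqref{eq:long}.

Consider the trigonometric polynomials
$f_j(\xi)=(\cos\pi\xi_1\cos\pi\xi_2)^{2j}$ on $\T^2$. They decrease to the
indicator function of the origin. The self-adjoint operator
\[
 V_j=\frac1\Omega\sum_{t=0}^{\Omega-1}U^{-t}\Op_N(f_j)U^t
\]
commutes with $U$. We test it against the vector $\phi$ of proposition
\ref{prop:state}. The terms with $t\in\mathcal I$ have average $f_j(0)+o(1)$, and
$f_j(0)=1$. The remaining terms are bounded below by $-o(1)$, uniformly in $t$,
because $f_j\geq0$. So $\langle\phi,V_j\phi\rangle\geq\frac12-\kappa-o(1)$.

Let $\psi$ be a common eigenvector of $U$ and $V_j$ belonging to the largest
eigenvalue of $V_j$. Since $\kappa$ was arbitrary, we obtain for each fixed $j$
\[
 \langle\psi,\Op_N(f_j)\psi\rangle=\langle\psi,V_j\psi\rangle\geq\tfrac12-o(1).
\]
Now let $j=j(x)\to\infty$ so slowly that this remains true, and that
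$\Op_N(f_i-f_j)\geq-1/j$ for all $i\leq j$. Any quantum limit $\mu$ of a
subsequence of the resulting eigenvectors has $\int f_i\,\mathrm d\mu\geq\frac12$
for every $i$. Thus $\mu(\{0\})\geq\frac12$. By theorem \ref{thm:fn},
$\mu=\frac12\delta_0+\frac12\mathrm{Leb}$, and so the whole sequence converges to
this measure.
\end{proof}

Every prime factor $p$ of the modulus \eqref{eq:N} divides some $u_{qL}$, so
$P(p)\leq2xL$. This is consistent with \eqref{eq:main2}. It also shows that
$P(p)$ cannot be replaced by $P(N)$ in corollary \ref{cor:que}(b).

The two exponents in \eqref{eq:gamma} have a common origin. In both arguments the
period is essentially the order of the roots of a cyclotomic product of some
degree $d$, and is at most $\exp(d^{1/2+o(1)})$. The determinant bound of section
\ref{sec:que} shows that $\log N$ must be at least of order $d\log\log N$. The
construction above spends $\log N=d^{3/2+o(1)}$, because $\lambda^L$ has to
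dominate the constant $W$ of lemma \ref{lem:small}. Whether this extra cost is
unavoidable remains open.

\appendix

\section{Integer sequences of low rank}\label{app:kron}

For an integer polynomial $f$, let $\|f\|$ be the sum of the moduli of its
coefficients. Let $\hgt$ be the absolute logarithmic Weil height. We use the
following standard facts \cite[chapter 1]{BG}:
\begin{itemize}
\item a divisor of $f$ in $\Z[z]$ has norm at most $2^{\deg f}\|f\|$;
\item $\hgt(\gamma^j)=j\hgt(\gamma)$ for $j\geq0$, and
$\hgt(\gamma/\gamma')\leq\hgt(\gamma)+\hgt(\gamma')$;
\item $\hgt(f(\gamma))\leq\deg f\cdot\hgt(\gamma)+\log\|f\|$ for $f\neq0$.
\end{itemize}
We also need a weak form of Dobrowolski's theorem \cite{Dob}. There is an
absolute $c>0$ such that a non-zero algebraic number of degree at most $d$, which
is not a root of unity, has height at least $c/d^2$.

\begin{lemma}\label{lem:kron}
Let $N$ be large, $\Lambda=\log N$, $d\leq\Lambda$ and
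$J=\lfloor\Lambda^5\rfloor$. Let $y_0,\ldots,y_{2J}$ be integers of modulus at
most $N$. Suppose that the matrix $(y_{s+q})$, $0\leq s\leq J$, $0\leq q\leq d$,
has rank at most $d$. Then there is a product $F$ of cyclotomic polynomials,
possibly empty and of degree at most $d$, with $(F(S)y)_j=0$ for
$d\leq j\leq J$.
\end{lemma}

\begin{proof}
By Cramer's rule, the $d+1$ columns satisfy a non-trivial integer relation with
coefficients at most $d!\,N^d$. This is a non-zero polynomial $f$ of degree at
most $d$ with $(f(S)y)_j=0$ for $0\leq j\leq J$. Every divisor of $f$ has norm at
most $\exp(3\Lambda^2)$. Remove from $f$ its content and any power of $z$. What
remains still annihilates $y$ on the interval $\mathcal J=[d,J]$.

It is enough to show that a non-cyclotomic irreducible factor can be removed as
well, without changing $\mathcal J$. So suppose that a divisor $pf'$ of $f$
annihilates $y$ on $\mathcal J$, where $p$ is irreducible and its roots are
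neither zero nor roots of unity. Put $w=f'(S)y$. This is an integer sequence
bounded by $N\exp(3\Lambda^2)$, and $p(S)w=0$ on $\mathcal J$.

For a root $\gamma$ of $p$, let $p_\gamma(z)=p(z)/(z-\gamma)$ and
$\chi=p_\gamma(S)w$. Then $\chi_{j+1}=\gamma\chi_j$ on $\mathcal J$. Each
$\chi_j$ is the value at $\gamma$ of an integer polynomial of degree less than
$d$ and norm at most $\exp(7\Lambda^2)$. If $\chi_d\neq0$, then
$\gamma^{J-d}=\chi_J/\chi_d$, and taking heights gives
\[
 (J-d)\hgt(\gamma)\leq2d\hgt(\gamma)+14\Lambda^2 .
\]
This is impossible for large $N$, since $\hgt(\gamma)\geq c\Lambda^{-2}$. Hence
$p_\gamma(S)w=0$ on $\mathcal J$ for every root $\gamma$. The roots of $p$ are
distinct, so the constant polynomial $1$ is a linear combination of the
$p_\gamma$. Therefore $w=0$ on $\mathcal J$, as required.
\end{proof}

\section{The order of a cyclotomic product}\label{app:lcm}

The next estimate is the familiar bound for the order of a torsion element of
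$\mathrm{GL}(D,\Z)$; see \cite{LN} for sharper forms.

\begin{lemma}\label{lem:lcm}
Let $F$ be a product of cyclotomic polynomials, of degree at most $D$, where
$D\geq3$. Let $Q$ be the least common multiple of those $m$ with $\Phi_m\mid F$.
Then $\log Q=\Ord(\sqrt{D\log D})$.
\end{lemma}

\begin{proof}
Assign each prime power $p^e>2$ that exactly divides $Q$ to some $m$ with
$\Phi_m\mid F$ and $p^e\mid m$. The numbers $\varphi(p^e)$ assigned to a given
$m$ are at least $2$ and have product at most $\varphi(m)$. So their sum is at
most $\varphi(m)$. Since $p^e\leq2\varphi(p^e)$, the sum of all these prime
powers is at most $2D$.

Let $Y=3\sqrt{D\log D}$. The prime powers not exceeding $Y$ contribute $\Ord(Y)$
to $\log Q$, by Chebyshev's estimate. The function $(\log z)/z$ decreases for
$z\geq3$, so the others contribute at most $2D(\log Y)/Y$. Both bounds are
$\Ord(\sqrt{D\log D})$.
\end{proof}

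\end{document}
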